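\documentclass[11pt]{article}

\usepackage{cite}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newenvironment{proof}{\noindent\emph{Proof. }}{\hfill$\Box$\medskip}
\newcommand{\socc}{\mathit{socc}}
\newcommand{\eps}{\varepsilon}

\title{The Ehrenfeucht--Mycielski Sequence is Normal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent We study the q-gram frequencies of the Ehrenfeucht--Mycielski sequence, the binary sequence in which every bit contradicts the prediction made by the longest match. The balance conjecture, which dates from 1992, says that the frequency of ones tends to $1/2$. The best earlier result known to us places its limit points in $[1/4,3/4]$. We prove the conjecture and, more generally, that every q-gram has limiting frequency $2^{-q}$. We also show that the longest repeat in the first $N$ bits has length $(1+o(1))\log_2 N$, and that all q-grams appear within the first $2^{2^{O(q)}}$ bits. The proofs follow the walk of the sequence in the de Bruijn graph and uncover a linear rule over $\mathbb{F}_2$ that governs its first occurrences.
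\end{abstract}

\section{Introduction}

The Ehrenfeucht--Mycielski sequence $x=0100110101110001\ldots$ starts with $x_1=0$ and continues as follows. Given $x_1\cdots x_t$, find its longest suffix that also occurs earlier, take the latest earlier occurrence, and let $x_{t+1}$ be the complement of the bit that follows it. We study how often each string of length $q$ (each q-gram) occurs in $x$. A binary sequence is \emph{normal} if, for every $q$, each q-gram has limiting frequency $2^{-q}$.

Prediction from the longest matching context is a basic tool in data compression and learning, and $x$ is the sequence on which this predictor is always wrong. Ehrenfeucht and Mycielski~\cite{em} introduced it in 1992 and asked how random it is. They proved that every binary string occurs in it. The statement that its frequency of ones tends to $1/2$, which is the case $q=1$ of normality, became known as the \emph{balance conjecture}.

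McConnell~\cite{mcconnell00} and Sutner~\cite{sutner} obtained the first partial results towards the conjecture. Kieffer and Szpankowski~\cite{ks} proved that every limit point of the frequency of ones lies in $[1/4,3/4]$, improving the earlier interval $[0.11,0.89]$. Herman and Soltys~\cite{hs} bounded the position by which all q-grams have appeared in terms of the Ackermann function. We know of no stronger results on either question.

We use only one property of the sequence. Call an infinite binary sequence \emph{contrary} if there is a $q_0\geq 1$ such that, whenever a string of length at least $q_0$ occurs twice, its first two occurrences are followed by different bits. The Ehrenfeucht--Mycielski sequence is contrary. So are its variants that start from an arbitrary finite seed or consult a different occurrence of the longest match (Lemma~\ref{lem:contrary}).

\begin{theorem}\label{thm:normal}
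Every contrary sequence is normal. More precisely, each fixed string of length $q$ occurs
$\left(2^{-q}+O\big((\log\log\log N)^{-1/3}\big)\right)N$
times in the first $N$ bits.
\end{theorem}
In particular, the balance conjecture is true. The same method gives two further results.

\begin{theorem}\label{thm:match}
The longest string that occurs twice in the first $N$ bits of a contrary sequence has length $(1+o(1))\log_2 N$.
\end{theorem}

\begin{theorem}\label{thm:all}
In a contrary sequence, every string of length $q$ occurs within the first $2^{2^{O(q)}}$ bits.
\end{theorem}
The length in Theorem~\ref{thm:match} is asymptotically the smallest possible for any binary sequence. Theorem~\ref{thm:all} replaces the Ackermann bound by a doubly exponential one. We do not expect this bound, or the error term in Theorem~\ref{thm:normal}, to be tight.

A natural approach to balance is to pair the two occurrences of each string that occurs exactly twice, since they are followed by different bits. However, such pairs need not cover almost all positions. We use instead the walk of $x$ in the de Bruijn graph. The subgraph that it traces resembles the q-gram graph that Bille, Cording, and G{\o}rtz~\cite{bcg} use to profile compressed strings, which is built online, receives an edge only when a new q-gram is read, and is then turned into a tree from which frequencies are read. We follow the walk for all $q$ at once. The new edges arrive in closed trails, and we deduce that the first two occurrences of almost every repeated string are also \emph{preceded} by different bits. This two-sided property yields a linear rule over $\mathbb{F}_2$. The rule forces a typical match, shortened by about $m$ bits, to have $2^{m-o(m)}$ different continuations. The tree of substrings has room for only a few such strings, and so no small set of blocks can account for many positions.

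\section{Preliminaries and Notation}

\subsection{Strings and Matches}

Logarithms are to base 2. We write $x[i:j]=x_i\cdots x_j$, and $\socc(s,w)$ is the number of occurrences of $s$ in $w$. Occurrences may overlap. A string $w$ has period $p\geq1$ if $w_i=w_{i+p}$ whenever both are defined.

The \emph{match} $w_t$ at time $t\geq1$ is the longest suffix of $x[1:t]$ that has an occurrence ending before $t$. It may be empty. We write $\alpha(t)=|w_t|$. Clearly $\alpha(t)<t$ and $\alpha(t+1)\leq\alpha(t)+1$. If $a$ is the bit preceding the suffix $w_t$, then the first occurrence of $aw_t$ ends at $t$. Hence \emph{each string is the match at no more than two times}. The following observation is standard.

\begin{lemma}\label{lem:contrary}
Suppose that for all $t\geq q_0$ the bit $x_{t+1}$ differs from the bit following some earlier occurrence of $w_t$. Then $x$ is contrary.
\end{lemma}
\begin{proof}
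Let $|v|\geq q_0$, and let the first two occurrences of $v$ end at $s<t$. Then $v$ is a suffix of $w_t$, so the only earlier occurrence of $w_t$ ends at $s$. Thus $x_{t+1}\neq x_{s+1}$.
\end{proof}

From now on $x$ is a fixed contrary sequence, and hidden constants may depend on $q_0$. For a prefix $T=x[1:N]$ we define
$$
K=\max_{t\leq N}\alpha(t) \qquad\text{and}\qquad n_q=|\{t \mid 1\leq t\leq N \text{ and } \alpha(t)\geq q\}| .
$$
Thus $K$ is the length of the longest repeat in $T$, and $n_q=N$ for $q\leq 0$.

\subsection{Branching Strings}

A string $v$ is \emph{branching} if both $v0$ and $v1$ occur in $T$.

\begin{lemma}\label{lem:branching}
At most $n_q$ branching strings have length at least $q$.
\end{lemma}
\begin{proof}
The branching strings are the nodes with two children in the trie of the suffixes of $T$. The trie has at most $N$ leaves and depth $N$, so we may assume $1\leq q\leq N$. Let $k_{T,q}$ be the number of distinct q-grams in $T$. The nodes of depth at least $q$ form a forest with $k_{T,q}$ roots and at most $N-q+1$ leaves. So at most $N-q+1-k_{T,q}$ of them have two children. This is the number of times at which a previously seen q-gram ends, which is $n_q$.
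\end{proof}

\subsection{Concentration}

\begin{lemma}[McDiarmid~\cite{mcdiarmid}]\label{lem:mcdiarmid}
Suppose that a function of $k$ independent uniform bits changes by at most $c$ when one bit is changed. Then it deviates from its mean by more than $d$ with probability at most $2\exp(-2d^2/(kc^2))$.
\end{lemma}

\section{Key Concepts}

\subsection{Excursions in the q-gram Graph}

The graph $G_{q+1}$ has a node for each q-gram and an edge for each $(q+1)$-gram read so far. An edge goes from its prefix of length $q$ to its suffix of length $q$. Reading $x$ is a walk that is at the node $x[t-q+1:t]$ at time $t\geq q$. The step at time $t\geq q+1$ creates a new edge exactly when $\alpha(t)\leq q$.

A \emph{$q$-excursion} is a maximal interval of times $t\geq q+1$ with $\alpha(t)\leq q$. We write it as $(s,s']$, and call it \emph{closed} if the walk is at the same node at times $s$ and $s'$. For example, the first match lengths of the Ehrenfeucht--Mycielski sequence are
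$$0,0,1,1,2,1,2,2,3,3,3,2,3,3,2,3.$$
Its first 2-excursions are $(2,8]$, $(11,12]$, and $(14,15]$. They are closed at the nodes $01$, $11$, and $00$. This walk, and the special role of the prefixes of $x$ in it, were studied by Sutner~\cite{sutner} and McConnell~\cite{mcconnell13}. The next lemma is a degree argument in the same spirit.

\begin{lemma}\label{lem:closed}
For $q\geq q_0$, every finite $q$-excursion is closed.
\end{lemma}
\begin{proof}
Consider an excursion $(s,s']$ and assume that the earlier ones are closed. Let $v$ be the node at time $s'$. The next step uses an old edge, so this is not the first occurrence of $v$. Since $x$ is contrary, it is not the second either. Hence $v$ has out-degree 2 at time $s'$. At that time the edges of the graph are partitioned into the trails of the excursions so far. If the last trail were not closed, $v$ would have in-degree 3, which is impossible.
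\end{proof}

\begin{lemma}\label{lem:prefix}
For $q_0\leq q\leq K$ we have $n_q\geq (K-q)^2/4$. In particular, $K=O(\sqrt N)$.
\end{lemma}
\begin{proof}
Let $\pi_i=x[1:i]$, and let $p$ be its least period. We claim that $p\geq(i-q_0)/2$. Otherwise $\pi_{p+q_0}$ occurs at offsets $0$ and $p$ and is followed by the same bit both times. It does not occur at an offset in between, since then $\pi_p$ would equal one of its nontrivial rotations and $\pi_i$ would have a smaller period. This contradicts that $x$ is contrary. It follows that any two occurrences of $\pi_i$ are at distance at least $(i-q_0)/2$.

Let $q\leq i<K$. The first $i$-excursion starts at the node $\pi_i$ and ends before time $N$. By Lemma~\ref{lem:closed}, $\pi_i$ has a second occurrence, ending at some $e_i\leq N$. This occurrence is not followed by $x_{i+1}$. So if $i+1<K$, the occurrence of $\pi_i$ that ends at $e_{i+1}-1$ is a later one, and $e_{i+1}-e_i\geq 1+(i-q_0)/2$.

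The intervals $[e_i-(i-q)/2,\,e_i]$ for $q\leq i<K$ are therefore disjoint. At each time in them, a prefix of length at least $q$ is repeated. Hence $n_q\geq\sum_{i=q}^{K-1}(i-q+1)/2\geq (K-q)^2/4$.
\end{proof}

\subsection{Regular Strings}

A \emph{defect} is a string whose first two occurrences lie in $T$ and are preceded by the same bit. A string is \emph{irregular} if it is a defect, is a prefix of $x$, or has length at most $q_0$. All other strings are \emph{regular}. So if a regular string occurs twice in $T$, its first two occurrences differ both in the preceding bit and in the following bit.

\begin{lemma}\label{lem:irregular}
Let $q_0<q\leq q'$ and $L\geq1$ be integers. At most $n_q/L+2^{L+2}(q'-q+1)$ irregular strings have length between $q$ and $q'$.
\end{lemma}
\begin{proof}
Let $v$ be a defect of length $j\in[q,q']$ whose second occurrence ends at $s\leq N$. Then $\alpha(s)>j$, and $vx_{s+1}$ is new. So a $j$-excursion starts at the node $v$ at time $s$. Different defects give different excursions. For each $j$, at most one of these excursions extends beyond time $N$.

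Suppose that the excursion of $v$ is $(s,s']$ with $s'\leq N$. We say that $v$ \emph{owns} the times $t\in(s,s']$ with $\alpha(t)=j$. It owns $s'$, because $\alpha(s'+1)>j$. The remaining times of $(s,s']$ form $(j-1)$-excursions. Now consider the steps at times $(s,s']$ in the graph $G_j$. By Lemma~\ref{lem:closed} they form a closed walk whose last edge is $v$, and each $(j-1)$-excursion is a closed subwalk. Deleting these subwalks leaves a closed walk through the edge $v$ whose length $p$ is the number of times owned by $v$. Hence $v$ has period $p$.

No time has two owners, so at most $n_q/L$ defects own more than $L$ times. For each length, the other irregular strings consist of fewer than $2^{L+1}$ strings with a period at most $L$, one prefix, and at most one defect whose excursion extends beyond $N$.
\end{proof}

Let $m\geq2$ be a parameter. A string $u$ is \emph{clean} if $vuv'$ is regular for all strings $v,v'$ of length at most $m$. If $\alpha(t)\geq m-1$ we write
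$$w_t=u_ty_t \qquad\text{with } |y_t|=m-1$$
and call $u_t$ the \emph{core} of $t$. A time $t$ is \emph{clean} if $t<N$, $\alpha(t)\geq m-1$, and $u_t$ is clean.

\begin{lemma}\label{lem:clean}
(a) If $q_0+m<q\leq K$ and $L\geq 1$, then the number of times $t\leq N$ with $\alpha(t)\geq q$ that are not clean is at most
$$1+(m+1)^2\,2^m\left(n_{q-m}/L+2^{L+2}(K-q+3m+1)\right).$$
(b) If $m\leq\log N$, then all but $O(m^22^mN/\log N)$ times $t\leq N$ are clean.
\end{lemma}
\begin{proof}
An irregular string prevents at most $(m+1)^2$ strings from being clean. Each core extends to at most $2^{m-1}$ matches, so it belongs to at most $2^m$ times. In (a), the irregular strings that matter have length between $q-m$ and $K+2m$, and we apply Lemma~\ref{lem:irregular}.

For (b), take $L=\lfloor(\log N)/4\rfloor$. By Lemmas~\ref{lem:prefix} and~\ref{lem:irregular}, there are $O(N/\log N)$ irregular strings of length at most $K+2m$. Finally, at most $2^m$ times have $\alpha(t)<m-1$.
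\end{proof}

\subsection{Marks and Codes}

We give each nonempty substring of $x$ a left mark $\lambda$ and a right mark $\rho$, both in $\mathbb{F}_2$. Let $a$ and $b$ be bits. We set $\lambda(av)=0$ if the first occurrence of $v$ is preceded by $a$, and $\lambda(av)=1$ otherwise. We set $\rho(vb)=0$ if the first occurrence of $v$ is followed by $b$, and $\rho(vb)=1$ otherwise.

\begin{lemma}\label{lem:sum}
Let $v$ be regular, and suppose that an occurrence of $v$ in $T$ is preceded by $a$ and followed by $b$ in $x$. Then
$$\lambda(avb)=\rho(avb)=\lambda(av)+\rho(vb).$$
\end{lemma}
\begin{proof}
If $v$ occurs only once in $T$, all four marks are $0$. Otherwise, exactly one of the first two occurrences of $v$ is preceded by $a$. It gives the first occurrence of $av$, and it is the earlier of the two if and only if $\lambda(av)=0$. Likewise, exactly one of them is followed by $b$. It gives the first occurrence of $vb$, and it is the earlier of the two if and only if $\rho(vb)=0$. Each of $\rho(avb)$ and $\lambda(avb)$ is $0$ exactly when these two occurrences of $v$ coincide.
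\end{proof}

This is the rule of Pascal's triangle modulo 2, known in ergodic theory from Ledrappier's three-dot system~\cite{ledrappier}. We use it to derive new continuations of a string from a known one.

Let $y$ be a string of length $m$ such that $uy$ occurs in $T$. The \emph{code} of $y$ with respect to $u$ is the polynomial
$$
\sum_{j=1}^{m}\rho\big(u\,y[1:j]\big)\,D^{m-j}\ \in\ \mathbb{F}_2[D].
$$
Let $P_u$ be the set of codes of all such $y$. The \emph{order} of a nonzero polynomial is the smallest exponent with a nonzero coefficient.

\begin{lemma}\label{lem:start}
If $t$ is clean, then $P_{u_t}$ contains a code of order $0$.
\end{lemma}
\begin{proof}
The match $w_t$ is regular. If it had two earlier occurrences, the first two would be preceded by different bits, and one of them would give a longer match. So the occurrence ending at $t$ is the second, and $\rho(w_tx_{t+1})=1$. This mark is the constant term of the code of $y_tx_{t+1}$.
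\end{proof}

\begin{lemma}\label{lem:move}
Let $u$ be clean, let $f\in P_u$ have order $g$, and let $0\leq h<m-g$. Then
$$f+D^g(1+D)^h\in P_u .$$
\end{lemma}
\begin{proof}
Let $f$ be the code of $y$, and let $d=m-g$. Consider the occurrence of $u$ that begins the first occurrence of $uy$. It has at least $m$ bits to its left, because $u$ is clean and prefixes are irregular. For $0\leq i\leq h$ and $0\leq j\leq m+1$, let $w(i,j)$ be this occurrence extended by $i$ bits to the left and $j$ bits to the right. Define
$$Z(i,j)=\rho(w(i,j))\ \text{ for } j\geq1, \qquad Z(i,0)=\lambda(w(i,0))\ \text{ for } i\geq1.$$
For $i,j\geq1$, the string $w(i-1,j-1)$ is regular and lies in $T$. So Lemma~\ref{lem:sum} shows that $Z(i,j)=\lambda(w(i,j))$ whenever $i\geq1$, and that
\begin{equation}\label{eq:pascal}
Z(i-1,j)=Z(i,j)+Z(i,j-1)\qquad\text{for } i,j\geq 1.
\end{equation}

We claim that $Z(i,d-i)=1$ and that $Z(i,j)=0$ for $j>d-i$. Each $w(i,m)$ contains the first occurrence of $uy$ and so is itself a first occurrence. Hence $Z(i,m+1)=0$ for all $i$. For $i=0$, the claim now just says that $f$ has order $g$. Suppose that it holds for $i-1$. By (\ref{eq:pascal}), $Z(i,j)$ is constant for $d-i+1\leq j\leq m+1$, so it is $0$ there. Taking $j=d-i+1$ in (\ref{eq:pascal}) gives $Z(i,d-i)=1$. This proves the claim.

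Next, take the first occurrence of the string $w(h,d-h-1)$, and consider the occurrence of $u$ at offset $h$ in it. It is no later than the previous one, so it is followed in $T$ by a string $y'$ of length $m$. Define $Z'(i,j)$ from this occurrence in the same way. It also satisfies (\ref{eq:pascal}). Marks depend only on the string, so $Z'(i,j)=Z(i,j)$ for $j<d-h$. Extensions of a first occurrence are first occurrences, so $Z'(h,j)=0$ for $j\geq d-h$.

Let $E=Z+Z'$. Then $E(h,j)=1$ exactly when $j=d-h$, and $E(i,0)=0$ for $1\leq i\leq h$. By (\ref{eq:pascal}) and induction on $k$,
$$E(h-k,j)=\binom{k}{j-d+h} \bmod 2 \qquad\text{for } 0\leq k\leq h \text{ and } 1\leq j\leq m.$$
In particular $E(0,j)=\binom{h}{d-j}\bmod 2$, which is the coefficient of $D^{m-j}$ in $D^g(1+D)^h$. So the code of $y'$ is $f+D^g(1+D)^h$.
\end{proof}

\section{Construction}

Let $t$ be a clean time with core $u$. We apply Lemma~\ref{lem:move} repeatedly to construct $2^{m-o(m)}$ codes in $P_u$. There are only $o(m)$ rounds, so each round must contribute many independent bits. This is possible because flipping bit $b$ of the exponent $h$ changes $D^g(1+D)^h$ first at the coefficient of $D^{g+2^b}$. We divide the polynomial into blocks and share the rounds among them so that almost every coefficient of every block is controlled by some bit. This use of a covering is inspired by Kirichenko's bound on exclusive-or sums of products~\cite{kirichenko}.

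\paragraph{Choosing the parameters.}
For sufficiently large $m$, let
$$
B=\lfloor(\log m)/2\rfloor,\qquad C=\lfloor B/\ln B\rfloor,\qquad \ell=\lfloor m/C\rfloor,\qquad R=\ell-2^{B+1}.
$$
There will be $C$ blocks of length $\ell$, and $R$ rounds numbered $g=0,\ldots,R-1$.

\paragraph{Coloring the rounds.}
Give each round $g$ a color $\chi(g)\in\{0,\ldots,C-1\}$. For $1\leq b\leq B$, we say that the pair $(g,b)$ \emph{covers} the pair $(\chi(g),\,g+2^b)$. Under a uniformly random coloring, a pair $(c,e)$ with $0\leq c<C$ and $2^B\leq e<R$ is left uncovered with probability $(1-1/C)^B\leq 1/B$. We fix a coloring for which the number $F$ of covered pairs satisfies
$$F\geq C(R-2^B)(1-1/B).$$

\paragraph{Selecting the free bits.}
For each covered pair, select one pair $(g,b)$ that covers it and call $(g,b)$ \emph{free}. The input to the construction is an arbitrary assignment of bits to the $F$ free pairs.

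\paragraph{Running the rounds.}
Start from a fixed code $f_0\in P_u$ of order $0$ (Lemma~\ref{lem:start}). In round $g$, set
$$
f_{g+1}=f_g+D^g(1+D)^{\chi(g)\ell+r_g},
$$
where $0\leq r_g<2^{B+1}$ is defined as follows. For $1\leq b\leq B$, bit $b$ of $r_g$ is the bit assigned to $(g,b)$ if this pair is free, and $0$ otherwise. Bit $0$ of $r_g$, the \emph{parity bit}, is chosen so that $D^{g+1}$ has coefficient $1$ in $f_{g+1}$. This is possible because the coefficient of $D^{g+1}$ in $D^g(1+D)^h$ is $h\bmod 2$. The output is $f_R$.

\subsection{Correctness}

Since $2^B\leq\sqrt m$, we have $F\geq m-O(m/\log m)$. Also $R\leq m/C$. So there is an absolute constant $c_0$ such that, with
$$\eps=\eps(m)=c_0\,\frac{\log\log m}{\log m},$$
we have $R\leq\eps m$ and $F-R\geq(1-\eps)m$ for all sufficiently large $m$.

\begin{lemma}\label{lem:many}
The construction has at least $2^{(1-\eps)m}$ different outputs, and each is a code of order $R$ in $P_u$.
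\end{lemma}
\begin{proof}
By the choice of the parity bits, $f_g$ has order $g$ for every $g$. We have $g+r_g<\ell$, and so $g+\chi(g)\ell+r_g<m$. Thus Lemma~\ref{lem:move} applies in every round, and $f_R\in P_u$. Write
$$
f_R=f_0+\sum_{c=0}^{C-1}(1+D)^{c\ell}\,\phi_c, \qquad\text{where } \phi_c=\sum_{g:\,\chi(g)=c}D^g(1+D)^{r_g}.
$$
Each $\phi_c$ has degree less than $\ell$. The $\phi_c$ are therefore the digits of $f_R+f_0$ in base $(1+D)^\ell$, and they are determined by $f_R$.

Consider two different assignments that lead to the same $R$ parity bits, with exponents $r_g$ and $r'_g$. Suppose that $r_g\neq r'_g$, and let $b$ be the lowest bit in which they differ. Then $(g,b)$ is free, and $|r_g-r'_g|$ is an odd multiple of $2^b$. Since $(1+D)^{2^b}=1+D^{2^b}$, the polynomial
$$D^g(1+D)^{r_g}+D^g(1+D)^{r'_g}$$
has order exactly $g+2^b$. Different free pairs cover different pairs, so among rounds of the same color these orders are distinct. A nonempty sum of polynomials with distinct orders is nonzero. Hence the two assignments differ in some $\phi_c$, and so in their output.

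At least $2^{F-R}$ assignments share the same parity bits, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem:manybranching}
If $t$ is clean, then at least $2^{(1-\eps)m}$ branching strings have the form $u_tv$ with $|v|=m-1-R$.
\end{lemma}
\begin{proof}
Let $y$ have a code of order $R$ in $P_{u_t}$. Let $v=y[1:m-1-R]$, and let $b$ be the next bit of $y$. Then $u_tvb$ occurs in $T$ and $\rho(u_tvb)=1$. So the first occurrence of $u_tv$ is an earlier one and is followed by the other bit. Thus $u_tv$ is branching. The coefficients of the code above $D^R$ are determined by $u_tv$, so different codes of order $R$ give different strings $v$. Now apply Lemma~\ref{lem:many}.
\end{proof}

\subsection{Analysis}

We now show that the block $y_t$ rarely falls in a small set, even if the set may depend on the core.

\begin{lemma}\label{lem:count}
Let $m$ be sufficiently large and let $\eta>0$. For each string $u$, let $Y_u$ be a set of at most $2^{(1-\eta)m}$ strings. For every $q\geq0$, the number of clean times $t$ with $\alpha(t)\geq q$ and $y_t\in Y_{u_t}$ is at most
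$$2\cdot 2^{-(\eta-\eps)m}\,n_{q-R}.$$
\end{lemma}
\begin{proof}
Let $U$ be the set of cores of the clean times with $\alpha(t)\geq q$. The branching strings in Lemma~\ref{lem:manybranching} have length $\alpha(t)-R\geq q-R$. Each of them determines its core, by deleting the last $m-1-R$ bits. Lemma~\ref{lem:branching} therefore gives $|U|\cdot2^{(1-\eps)m}\leq n_{q-R}$. There are at most $|U|\cdot 2^{(1-\eta)m}$ strings $uy$ with $u\in U$ and $y\in Y_u$, and each is the match at no more than two times.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:normal}. }
Fix a string $s$ of length $q$. Let $N$ be large, and set $m=\lfloor(\log\log N)/2\rfloor$ and $\theta=q\sqrt{2\eps}$. Let $Y$ be the set of strings $y$ of length $m-1$ with
$$\left|\frac{\socc(s,y)}{m-q}-2^{-q}\right|>\theta .$$
For a uniformly random $y$, the mean of $\socc(s,y)$ is $(m-q)2^{-q}$, and changing one bit changes $\socc(s,y)$ by at most $q$. By Lemma~\ref{lem:mcdiarmid}, $|Y|\leq 2^m\exp(-\theta^2m/q^2)\leq 2^{(1-2\eps)m}$.

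Apply Lemma~\ref{lem:count} with threshold $0$, $\eta=2\eps$, and $Y_u=Y$ for all $u$. At most $2\cdot2^{-\eps m}N$ clean times have $y_t\in Y$. By Lemma~\ref{lem:clean}(b), $O(m^22^{-m}N)$ times are not clean. Both quantities are $O(\eps N)$. So only $O(\eps N)$ of the windows of length $m-1$ in $T$ belong to $Y$.

Now sum $\socc(s,y)/(m-q)$ over all windows $y$ of length $m-1$ in $T$. By the above, the sum is $(2^{-q}+O(\sqrt\eps))N$. Every occurrence of $s$ lies in exactly $m-q$ windows, except for $O(m)$ occurrences near the ends of $T$, so the sum is also $\socc(s,T)+O(m)$. Finally, $\sqrt\eps=O((\log\log\log N)^{-1/3})$.\hfill$\Box$

\subsection{Bounding the match length}

To prove Theorem~\ref{thm:match} we apply Lemma~\ref{lem:count} only to the times with a long match. The q-grams ending at these times turn out to have entropy close to $q$, which is possible only if $q$ is at most about $\log N$.

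\medskip
\noindent\emph{Proof of Theorem~\ref{thm:match}. }
The $N-K$ substrings of $T$ of length $K+1$ are distinct. So $N-K\leq2^{K+1}$, and $K\geq\log N-O(1)$.

For the upper bound, suppose that there is a $\gamma>0$ such that $K\geq(1+3\gamma)\log N$ for infinitely many $N$. We let $N$ tend to infinity through these values. Fix $0<\eta<1$ with $(1+\gamma)(1-\eta)^2>1$. Since $\eps(m)\to0$, we can then fix a large constant $m$ such that
\begin{equation}\label{eq:m}
2\cdot2^{-(\eta-\eps)m}\cdot 2^{\eps m/\gamma}\leq\eta .
\end{equation}

\paragraph{Choosing the threshold.}
Let $Q=\lfloor(1+2\gamma)\log N\rfloor$, and choose $q\in\{0,\ldots,Q\}$ to maximize $n_q2^{q/\gamma}$. Since $n_Q\geq1$ and $n_q\leq N$, we have $q\geq Q-\gamma\log N\geq(1+\gamma)\log N-1$. By maximality,
\begin{equation}\label{eq:slow}
n_{q-j}\leq 2^{j/\gamma}n_q \qquad\text{for } 0\leq j\leq q.
\end{equation}
Lemma~\ref{lem:prefix} gives $\gamma\log N\leq K-q\leq2\sqrt{n_q}$. Hence $n_q\to\infty$ and $q=o(n_q)$. By (\ref{eq:slow}) and Lemma~\ref{lem:clean}(a) with $L=\lfloor(\log n_q)/4\rfloor$, only $o(n_q)$ of the $n_q$ times with $\alpha(t)\geq q$ are not clean.

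\paragraph{Removing the excursions.}
Two consecutive times with $\alpha(t)\geq q$ are either adjacent or separated by a $(q-1)$-excursion, which is closed by Lemma~\ref{lem:closed}. So the q-grams ending at these times are the consecutive edges of a walk in $G_q$. In other words, they are the consecutive q-grams of a string $S$ of length $n_q+q-1\leq N$.

Regard $S$ as a cyclic string, and let $V$ be the q-gram at a uniformly random position. Write $V=V'V''$ with $|V''|=m-1$, and let $H$ denote Shannon entropy. Cut $V$ into blocks of length $m-1$, starting from the right. By cyclic symmetry, the entropy of a full block given the $q-m+1$ bits before it in $S$ is $H(V''\mid V')$. Conditioning on fewer bits does not decrease entropy, so the chain rule gives
\begin{equation}\label{eq:entropy}
\log N\geq H(V)\geq\left\lfloor\frac{q}{m-1}\right\rfloor H(V''\mid V').
\end{equation}

\paragraph{Bounding the entropy.}
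Call $y$ \emph{likely after} $v$ if $\Pr[V'=v]>0$ and $\Pr[V''=y\mid V'=v]\geq2^{-(1-\eta)m}$. For a string $u$ of length at least $q-m+1$, let $Y_u$ be the set of strings that are likely after the suffix of $u$ of that length. For shorter $u$, let $Y_u$ be empty. Then $|Y_u|\leq2^{(1-\eta)m}$.

By Lemma~\ref{lem:count}, (\ref{eq:m}), (\ref{eq:slow}), and $R\leq\eps m$, at most $\eta n_q$ clean times with $\alpha(t)\geq q$ have $y_t\in Y_{u_t}$. The times that are not clean, together with the $q-1$ windows that wrap around $S$, account for $o(n_q)$ positions. So $V''$ is likely after $V'$ with probability at most $\eta+o(1)$, and
$$H(V''\mid V')\geq(1-\eta-o(1))(1-\eta)m.$$
Now (\ref{eq:entropy}) gives $\log N\geq\big((1+\gamma)(1-\eta)^2-o(1)\big)\log N$, which contradicts the choice of $\eta$.\hfill$\Box$

\subsection{Finding all q-grams}

Finally, a simpler version of the construction shows that a single clean time forces all short strings to occur.

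\medskip
\noindent\emph{Proof of Theorem~\ref{thm:all}. }
We may assume that $q\geq2$ is a power of two. Let $m=2q$. By Lemma~\ref{lem:clean}(b), there is an $N=2^{O(m^22^m)}=2^{2^{O(q)}}$ for which a clean time exists. Let $u$ be its core, and let $f_0\in P_u$ have order $0$. Given bits $\beta_0,\ldots,\beta_{q-1}$, set
$$
f_{g+1}=f_g+D^g(1+D)^{p_g+q\beta_g}=f_g+D^g(1+D)^{p_g}(1+\beta_gD^q) \qquad\text{for } g=0,\ldots,q-1.
$$
Here $p_{q-1}=0$, and for $g<q-1$ the bit $p_g$ is chosen so that $f_{g+1}$ has order $g+1$. In every round $g+p_g+q\beta_g<m$, so $f_q\in P_u$ by Lemma~\ref{lem:move}.

The bits $p_g$ depend only on coefficients below $D^q$, and so not on the bits $\beta_g$. Therefore
$$f_q=f^*+D^q\sum_{g=0}^{q-1}\beta_g\,D^g(1+D)^{p_g}$$
for a fixed polynomial $f^*$. The $q$ polynomials $D^g(1+D)^{p_g}$ have degree less than $q$ and distinct orders, so they span all polynomials of degree less than $q$. Hence the coefficients of $D^q,\ldots,D^{2q-1}$ in $f_q$ take all $2^q$ combinations of values. These coefficients of a code are determined by the first $q$ bits after $u$. So $u$ is followed in $T$ by all $2^q$ strings of length $q$.\hfill$\Box$

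\begin{thebibliography}{10}

\bibitem{bcg}
P.~Bille, P.~H. Cording, and I.~L. G{\o}rtz.
\newblock Compact q-gram profiling of compressed strings.
\newblock In {\em Proc. 24th CPM}, 2013.

\bibitem{em}
A.~Ehrenfeucht and J.~Mycielski.
\newblock A pseudorandom sequence---how random is it?
\newblock {\em Amer. Math. Monthly}, 99(4):373--375, 1992.

\bibitem{hs}
G.~Herman and M.~Soltys.
\newblock On the {E}hrenfeucht--{M}ycielski sequence.
\newblock {\em J. Discrete Algorithms}, 7(4):500--508, 2009.

\bibitem{ks}
J.~C. Kieffer and W.~Szpankowski.
\newblock On the {E}hrenfeucht--{M}ycielski balance conjecture.
\newblock In {\em Proc. Conference on Analysis of Algorithms (AofA)}, DMTCS Proceedings AH, 2007.

\bibitem{kirichenko}
K.~D. Kirichenko.
\newblock An upper bound for complexity of polynomial normal forms of {B}oolean functions.
\newblock {\em Discrete Math. Appl.}, 15(4):351--360, 2005.

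\bibitem{ledrappier}
F.~Ledrappier.
\newblock Un champ markovien peut \^etre d'entropie nulle et m\'elangeant.
\newblock {\em C. R. Acad. Sci. Paris S\'er. A}, 287:561--563, 1978.

\bibitem{mcconnell00}
T.~R. McConnell.
\newblock Laws of large numbers for some non-repetitive sequences.
\newblock Manuscript, Syracuse University, 2000.

\bibitem{mcconnell13}
T.~R. McConnell.
\newblock De{B}ruijn strings, double helices, and the {E}hrenfeucht--{M}ycielski mechanism.
\newblock arXiv preprint, 2013.

\bibitem{mcdiarmid}
C.~McDiarmid.
\newblock On the method of bounded differences.
\newblock In {\em Surveys in Combinatorics}, pages 148--188. Cambridge University Press, 1989.

\bibitem{sutner}
K.~Sutner.
\newblock The {E}hrenfeucht--{M}ycielski sequence.
\newblock In {\em Proc. 8th CIAA}, pages 282--293, 2003.

\end{thebibliography}

\end{document}
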